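\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\MY}{\mathrm{MY}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PU}{PU}
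\DeclareMathOperator{\vol}{vol}

\title{Uniformization of minimal log-canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the projective log-canonical pairs with standard coefficients and nef log-canonical divisor that are extremal for the Miyaoka-Yau inequality attached to their numerical dimension $\nu$. Equality holds if and only if the klt locus has a finite orbifold cover which is a principal torus bundle over an abelian scheme over a $\nu$-dimensional ball quotient of finite volume, the abelian scheme being constant unless $\nu=1$.

No further assumption is made on the singularities, and abundance is a conclusion rather than a hypothesis. This extends Cadorel's characterization of Baily-Borel-Mok compactifications to all numerical dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $B=\Gamma\backslash\B^n$ be the quotient of the complex ball by a torsion-free lattice, with $n\geq2$. Its Baily-Borel-Mok compactification $B^*$ \cite{BB66,Mok12} is log-canonical, has ample canonical divisor, and realizes equality in the Miyaoka-Yau inequality. Cadorel \cite{Cad24} proved that these properties characterize such compactifications among the varieties whose singularities are isolated and admit a log-resolution with all discrepancies equal to $-1$.

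In this article we replace ampleness by nefness, with no condition on the numerical dimension. We also remove both assumptions on the singularities, and allow a boundary. Ball quotients are then no longer the only solutions.

\begin{defi}
A \emph{model variety} is an algebraic principal $(\C^*)^s$-bundle over an abelian scheme $\cA\to B$, where $B=\Gamma\backslash\B^d$ for a torsion-free lattice $\Gamma$, and where $\cA$ is the product of $B$ with an abelian variety if $d\geq2$. The integers $s$, $d$ and $\dim\cA-d$ may be zero.
\end{defi}

A \emph{pair} will be a complex projective log-canonical pair $(X,\Delta)$ of dimension $n\geq2$, with coefficients in $\{1-\frac1m\mid m\geq1\}\cup\{1\}$. It is \emph{minimal} if $K:=K_X+\Delta$ is nef. We then write $\nu$ for the numerical dimension of $K$, and
\[
\MY:=2(\nu+1)\,c_2(X,\Delta)-\nu\,K^2,
\]
where $c_2$ is the orbifold Chern class (see Section~\ref{sec:chern}). Let $U\subset X$ be the klt locus of the pair. An \emph{orbifold cover} of $U$ is a finite surjective morphism $U'\to U$ from a smooth variety, with ramification index $m$ along every prime divisor lying over a divisor of coefficient $1-\frac1m$ in $\Delta$ (including $m=1$).

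\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a minimal pair, and let $H$ be ample. There exists $\varepsilon_0>0$ such that
\begin{equation}\label{eq:MY}
\MY\cdot(K+\varepsilon H)^{n-2}\geq0\qquad(0<\varepsilon<\varepsilon_0),
\end{equation}
and such that the following are equivalent:
\begin{enumerate}[(i)]
\item equality holds in \eqref{eq:MY} for some $\varepsilon\in(0,\varepsilon_0)$;
\item $\MY\cdot H_1\cdots H_{n-2}=0$ for all Cartier divisors $H_i$;
\item $U$ has an orbifold cover by a model variety.
\end{enumerate}
In this case, the base of the model variety has dimension $\nu$, and $K$ is semi-ample. If moreover $\nu=n$, then $(U,\Delta|_U)$ is the orbifold $\Gamma\backslash\B^n$ for some lattice $\Gamma$, and the log-canonical model of $(X,\Delta)$ is its Baily-Borel-Mok compactification.
\end{thm}

The main theorem of \cite{Cad24} is recovered by taking $\Delta=0$ and $H=K$, since its hypotheses force $U=X_{\rm reg}$. For $\nu<n$, there are solutions which are not covered by products. The projective cone over an abelian variety, with its hyperplane at infinity, has $\nu=0$, and $U$ is a $\C^*$-bundle with non-zero Chern class. Universal abelian schemes over modular curves give non-isotrivial examples with $\nu=1$.

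When $K$ is big, the classical Miyaoka-Yau number already suffices.

\begin{thm}\label{thm:big}
Let $(X,\Delta)$ be a pair with $K$ nef and big, such that
\[
\big(2(n+1)\,c_2(X,\Delta)-nK^2\big)\cdot K^{n-2}=0.
\]
Then $K$ is semi-ample, and the log-canonical model of $(X,\Delta)$ is the Baily-Borel-Mok compactification of an orbifold $\Gamma\backslash\B^n$ of finite volume. If $K\cdot C>0$ for every curve $C$ meeting $U$, then $(U,\Delta|_U)$ is this orbifold.
\end{thm}

For $\nu\leq2$, any polarization can be used.

\begin{corol}\label{cor:miyaoka}
Let $(X,\Delta)$ be a minimal pair and let $H$ be ample. Then $(3c_2(X,\Delta)-K^2)\cdot H^{n-2}=0$ if and only if $U$ has an orbifold cover by a model variety whose base has dimension at most $2$.
\end{corol}

For each $\nu\geq3$, on the contrary, the restriction to small $\varepsilon$ in \eqref{eq:MY} is necessary. Take $X=B\times X'$, where $B$ is a compact ball quotient surface and $X'$ is a minimal manifold of numerical dimension $\nu-2$. If $H'$ is ample on $X'$, then $\MY\cdot H'^{\,n-2}=\frac{2-\nu}{3}K_B^2\,H'^{\,n-2}<0$. Hence \eqref{eq:MY} fails for $H$ close to $H'$ and $\varepsilon$ large.
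\medskip

The first difficulty in the proof is that a complete intersection surface misses the log-canonical centers of codimension at least $3$. We show that equality propagates from $X$ to an \emph{ample} polarization on a suitable dlt model. This rests on the following adjunction inequality.

\begin{thm}[= Proposition~\ref{prop:adjunction}]
Let $(Y,\Delta_Y)$ be a dlt pair of dimension $n\geq3$, and let $E$ be a $\Q$-Cartier component of $\lfloor\Delta_Y\rfloor$, with different $\Delta_E$. For any product $\tau$ of $n-3$ nef classes, $c_2(Y,\Delta_Y)\cdot E\cdot\tau\geq c_2(E,\Delta_E)\cdot\tau$.
\end{thm}

On this model, one obtains a period map with values in a ball. The second difficulty is that, for $\nu<n$, this map only defines a transverse metric on a foliation whose leaves might spiral into the boundary, as happens at the cusps of a Hilbert modular surface. We exclude this by gluing local Busemann functions, with the help of Gongyo's abundance theorem for semi-log-canonical pairs.

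\subsection{Comparison with earlier work}

\begin{enumerate}
\item For $\nu=n$, klt varieties were treated by Greb-Kebekus-Peternell-Taji (see \cite{GKPT19} and its sequels), following Simpson \cite{Sim88}. Claudon-Graf-Guenancia \cite{CGG24} treated klt pairs with $K$ ample or numerically trivial. Guenancia-Taji \cite{GT22} proved the Miyaoka-Yau inequality for minimal dlt pairs. In the open case, besides \cite{Cad24}, there are criteria for smooth log pairs by Deng \cite{Den22}, and for stacks by Chowdhury-Costantini-Patel \cite{CCP26}. Theorem~\ref{thm:big} answers the question, raised in \cite{Cad24}, of whether log-canonicity suffices. It also proves the statement of Yau discussed there, in which $K$ is nef, big and ample modulo the boundary.

\item The closest result in intermediate numerical dimension is due to M\"uller \cite{Mul26}. He introduced \eqref{eq:MY}, and proved Theorem~\ref{thm:main} when $X$ is klt, $\Delta=0$ and $\nu\geq2$. The case $\nu\leq2$ for such varieties is due to Iwai-Matsumura-M\"uller \cite{IMM24}. There are then no cusps and no toric directions. Section~\ref{sec:inequality} adapts their arguments and those of Miyaoka \cite{Miy87}, and the idea of using a Shafarevich map in Section~\ref{sec:uniformization} also appears in \cite{Mul26}. When $K_X$ is semi-ample, M\"uller also has a birational statement assuming only that the first coefficients of the polynomial \eqref{eq:MY} vanish. We extend that statement only for $\nu=n$, in Theorem~\ref{thm:big}.

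\item For log smooth reduced pairs with $\nu=0$, the structure theorem is due to Druel-Lo Bianco \cite{DLB22}; see also Iwai \cite{Iwa21}. We apply it to the fibers at the end of the proof.

\item A proof of log abundance has been announced in \cite{OAI26}. We do not use it.
\end{enumerate}

\subsection{Organization of the article}

\begin{enumerate}
\item Section~\ref{sec:notation}: dlt models, Chern classes, and the results we quote.
\item Section~\ref{sec:inequality}: the inequality, and the filtration produced by equality.
\item Section~\ref{sec:propagation}: propagation of equality to an ample polarization.
\item Section~\ref{sec:flat}: construction of the flat structures and of the period map.
\item Section~\ref{sec:asymptotic}: behaviour of the period map along the boundary.
\item Section~\ref{sec:uniformization}: uniformization of the dlt model.
\item Section~\ref{sec:proofs}: the converse implication, and proofs of the results above.
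\end{enumerate}

\section{Notation and preliminary remarks}\label{sec:notation}

\subsection{Conventions}
We follow \cite{KM98}. We keep the letter $K$ on crepant models and covers, and often omit pull-backs of divisor classes. Classes are rational unless stated otherwise. A \emph{nef product} is a product $\sigma$ of $n-2$ nef $\Q$-Cartier classes. An open subset is \emph{big} if its complement has codimension at least $2$. The finite covers of analytic germs that we use are \'etale over a Zariski open set. They are therefore algebraic over an \'etale neighborhood, and algebraic results apply to them.

\subsection{Good models}
The use of independent coefficients in the next proof comes from \cite{Kol21}.

\begin{lem}\label{lem:good}
Every pair has a crepant projective birational model $\pi:(Y,\Theta+D)\to(X,\Delta)$, with $D$ reduced and $\lfloor\Theta\rfloor=0$, such that:
\begin{enumerate}
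\item $(Y,\Theta+D)$ is a dlt pair, and the components of $D$ are $\Q$-Cartier;
\item $-N$ is $\pi$-ample for some effective divisor $N$ supported on $D$;
\item $\pi^{-1}(U)=Y\setminus D$, and $\pi$ is an isomorphism over $U$.
\end{enumerate}
We call it a \emph{good model}.
\end{lem}

\begin{proof}
Take a log-resolution $p:W\to X$ carrying an effective exceptional $p$-anti-ample divisor, and let $\Delta_W=p_*^{-1}\Delta+\mathrm{Exc}(p)$. Then $K_W+\Delta_W=p^*K+G$, with $G\geq0$ exceptional. By perturbation, there is an effective $p$-anti-ample $\R$-divisor $N_W$ with support $\lfloor\Delta_W\rfloor$, whose coefficients are linearly independent over $\Q$. For small $t>0$, the klt pair $(W,\Delta_W-tN_W)$ has a log-canonical model $\phi:W\dashrightarrow Y$ over $X$ \cite{BCHM10}. We denote push-forwards by a subscript $Y$.

The divisor $G_Y-tN_Y$ is $\pi$-ample, so $G_Y\leq tN_Y$ by the negativity lemma. For $t$ small, this forces $G_Y=0$. Thus $\pi$ is crepant, and $-N_Y$ is $\R$-Cartier and $\pi$-ample. By linear independence, each component of $N_Y$ is $\Q$-Cartier, and a rational perturbation gives (2). Every contracted curve lies in $D$, so each fiber of $\pi$ is a point or is contained in $D$. Hence (3) will follow from (1).

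Choose a general effective ample $\R$-divisor $L\sim_{\R,X}-tN_W$. Then $(Y,\Delta_Y+L_Y)$ is the log-canonical model of $(W,\Delta_W+L)$ over $X$, so $L_Y$ contains no log-canonical center of $(Y,\Delta_Y)$. If $\phi^{-1}$ is not defined at $y$, the total transform of $y$ has positive dimension. It then meets $L$, so $y\in L_Y$. Outside $L_Y$, the map $\phi^{-1}$ is thus a birational morphism to a smooth variety without exceptional divisor, hence an open immersion. This proves that the pair is dlt.
\end{proof}

\subsection{Orbifold Chern classes}\label{sec:chern}
Let $(Y,\Theta+D)$ be a dlt pair. There is an open set $Y^\circ\subset Y$, with complement of codimension at least $3$, which is the coarse space of a smooth Deligne-Mumford stack $\cY$ with trivial generic stabilizer and branch divisor $\Theta$. The reduced preimage $\cD$ of $D$ has simple normal crossings on $\cY$ (see \cite{GT22,CGG24}). We put
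\[
\Omega:=\Omega^1_{\cY}(\log\cD),\qquad\text{so that } c_1(\Omega)=K.
\]
We freely remove subsets of codimension $3$ from $Y^\circ$. In particular, a given reflexive sheaf on $\cY$ may be assumed locally free. There exists a finite Galois cover $Z\to Y$, with $Z$ normal, which factors through $\cY$ over $Y^\circ$; we call it an \emph{adapted cover}.

General complete intersection surfaces lie in $Y^\circ$. Hence, by multilinearity, the numbers $\ch_2(\cG)\sigma$ and $\xi\xi'\sigma$ are defined for sheaves $\cG$ and divisor classes $\xi,\xi'$ on $\cY$. For a nef product $\sigma$, the form $\xi\xi'\sigma$ has at most one positive eigenvalue, by the Hodge index theorem. We write $\xi\equiv_\sigma\xi'$ if $\xi-\xi'$ is in its kernel.

For an arbitrary pair, we set $c_2(X,\Delta)\cdot\sigma:=c_2(\Omega)\cdot\pi^*\sigma$ on a good model. Note that
\[
\MY=K^2-2(\nu+1)\ch_2(\Omega).
\]
If $S$ is cut out by general members $H_i$ of free linear systems, the conormal sequence and the Gauss-Bonnet formula give
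\begin{equation}\label{eq:euler}
c_2(X,\Delta)\cdot S=e_{\rm orb}(S\cap U)-\Big(K\sum_iH_i+\sum_{i\leq j}H_iH_j\Big)\cdot S.
\end{equation}
Thus the definition does not depend on the model. It agrees with that of \cite{Cad24} if $\Delta=0$ and $X$ is smooth in codimension $2$.

On a compact orbifold surface, for a bundle $\cV$ of rank $r$ and a fixed line bundle $\mathcal L$, the Kawasaki-Riemann-Roch formula gives
\begin{equation}\label{eq:RR}
\chi(\Sym^m\cV\otimes\mathcal L)=\frac{m^{r+1}}{(r+1)!}\,(c_1^2-c_2)(\cV)+O(m^r).
\end{equation}
As in \cite{Wah93}, we use it to compare Chern classes.

\begin{lem}\label{lem:contraction}
Let $(X_1,\Delta_1)\to(X_2,\Delta_2)$ be a crepant birational morphism of pairs, and let $\sigma$ be a nef product on $X_2$. Then $c_2(X_1,\Delta_1)\sigma\geq c_2(X_2,\Delta_2)\sigma$, with equality if every exceptional divisor has coefficient $1$.
\end{lem}

\begin{proof}
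We may assume that $\sigma$ is the class of a general complete intersection $S_2$ of very ample divisors. Let $S_1$ be its preimage in a good model of $X_1$. The curves contracted by $S_1\to S_2$ are traces of exceptional divisors. If they all have coefficient $1$, the two surfaces have the same klt locus, and \eqref{eq:euler} gives equality.

In general, contract those of coefficient $<1$, to get crepant maps $S_1\to S'\to S_2$. The klt loci of $S'$ and $S_2$ coincide. Removing the reduced boundary from $S'$ leaves a klt surface, so $S'$ is an orbifold with nodal boundary. The direct image on $S'$ of $\Sym^m\Omega_{S_1}$ has finite colength in that of $\Sym^m\Omega_{S'}$, which is reflexive. By the Leray spectral sequence, $\chi(\Sym^m\Omega_{S_1})\leq\chi(\Sym^m\Omega_{S'})$. The two values of $c_1^2$ agree, so \eqref{eq:RR} gives $c_2(\Omega_{S_1})\geq c_2(\Omega_{S'})$. We conclude by \eqref{eq:euler}.
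\end{proof}

\subsection{Positivity and harmonic bundles}
We use the following results.

\begin{enumerate}
\item[(SP)] \cite[Theorem 1.3]{CP19} On a log smooth projective log-canonical $\Q$-pair with pseudo-effective log-canonical divisor, every quotient of the orbifold cotangent bundle has pseudo-effective determinant. Apply this on a log-resolution, with coefficient $1$ on the exceptional divisors. It follows that on a minimal dlt pair, quotients of $\Omega$ have non-negative degree on any product of $n-1$ nef classes.

\item[(SS)] \cite[Theorem C]{GT22} If a projective log-canonical $\Q$-pair has nef and big log-canonical divisor, its orbifold cotangent sheaf is semistable for that divisor. The coefficients need not be standard.

\item[(R)] \cite[Theorem 5.2, Corollary 5.4]{Lan04} Let slopes be defined by $n-1$ nef and big classes, the first of which is semi-ample. Stability and Harder-Narasimhan filtrations are preserved by restriction to a general member of a sufficiently large and divisible multiple of the first class.

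\item[(H1)] \cite[Theorems 6.5 and 9.4]{Moc06} A stable logarithmic Higgs bundle of rank $r$ on a log smooth projective surface satisfies $2\ch_2\leq c_1^2/r$. If $c_1\equiv0$ and $\ch_2=0$, it has a pluriharmonic metric off the boundary $\{s=0\}$ which is \emph{adapted}: in a local frame, its matrix and the inverse matrix are $O(|s|^{-\eta})$ for all $\eta>0$.

\item[(H2)] \cite{Moc07} A local system on a quasi-projective manifold is semisimple if and only if it underlies a tame purely imaginary harmonic bundle. The latter is unique up to isomorphism, and its flat subbundles are invariant under the Higgs field and its adjoint. Harmonic bundles with nilpotent Higgs field are of this type. Tame harmonic bundles extend to parabolic Higgs bundles on log smooth compactifications, compatibly with transverse restriction.

\item[(H3)] \cite{Sim90} Two adapted harmonic metrics on a logarithmic Higgs bundle over a curve have the same Chern connection and the same flat connection. They are proportional if the latter is irreducible.
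\end{enumerate}

Fix a nef product $\sigma$ on $Y$ and a nef class $P$ with $P^2\sigma>0$. We write
\[
\deg\cG=c_1(\cG)P\sigma,\qquad\mu(\cG)=\frac{\deg\cG}{\rk\cG},\qquad\widehat\mu(\cG)=\frac{\deg\cG}{\rk\cG+1}.
\]
For $\cG\subset\Omega$, the number $\widehat\mu(\cG)$ is the slope of the Higgs sheaf $\cG\oplus\cO$, whose field is the inclusion $\cG\to\cO\otimes\Omega$. Its maximum over the subsheaves of a given sheaf is attained at a vertex of the Harder-Narasimhan polygon.

\begin{lem}\label{lem:BG}
Let $\cG$ be a torsion-free sheaf of rank $r$ on $\cY$.
\begin{enumerate}[(a)]
\item If $\cG$ is semistable, then $2\ch_2(\cG)\sigma\leq c_1(\cG)^2\sigma/r$.
\item If $\cG\subset\Omega$ and $\widehat\mu(\cG')\leq\widehat\mu(\cG)$ for all $0\subseteq\cG'\subseteq\cG$, then $2\ch_2(\cG)\sigma\leq c_1(\cG)^2\sigma/(r+1)$.
\end{enumerate}
If $\sigma$ is a product of ample classes, equality implies that $\cG$ is locally free in codimension $2$. The same statements hold on root stacks of $\cY$ along components of $\cD$.
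\end{lem}

\begin{proof}
Taking the reflexive hull adds an effective cycle to $\ch_2$, so we may assume that $\cG$ is locally free. This also gives the assertion on equality. Pull back to a log-resolution $W$ of an adapted cover, which preserves Harder-Narasimhan polygons up to scale. Extend the pull-back to a torsion-free sheaf on $W$, contained in the logarithmic cotangent bundle in case (b). Add $\eta$ times an ample class to $P$ and to each factor of $\sigma$. The maxima of $\mu$ and $\widehat\mu$ increase by at most $O(\eta)$. By (R), they are unchanged, after normalization, on a general complete intersection surface $S$ of high degrees.

In case (b), a Higgs subsheaf of $\cG|_S\oplus\cO_S$ which meets $\cO_S$ non-trivially has slope at most $\widehat\mu$ of its projection to $\cG|_S$. Any other non-zero Higgs subsheaf embeds in the conormal bundle of $S$, and has negative slope. So in both cases, the Harder-Narasimhan slopes of the Higgs sheaf $\cG|_S$ or $\cG|_S\oplus\cO_S$ differ by $O(\eta)$. Apply (H1) to the reflexive hulls of its stable factors, and use the Hodge index theorem. This gives the required inequality up to $O(\eta^2)$, and we let $\eta\to0$. The proof is the same on a root stack.
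\end{proof}

\subsection{Parabolic isometries}
Let $T\in\PU(r,1)$ be parabolic. Use the Siegel model $\{l:=\operatorname{Im}y_r-\|y'\|^2>0\}$ of $\B^r$ in which $T$ fixes the point at infinity. The \emph{Busemann function} $b=-\log l$ is determined by $T$ up to an additive constant. It is Lipschitz, and it is a potential of the K\"ahler form $\omega_{\B}$. If $h$ denotes the metric on $\Omega^1_{\B^r}$, then $e^{(r+1)b}\det h$ is flat.

\begin{lem}\label{lem:parabolic}
The centralizer of $T$ preserves $b$. If $d(p_k,Tp_k)\to0$, then $b(p_k)\to-\infty$.
\end{lem}

\begin{proof}
An element commuting with $T$ fixes the point at infinity. If it did not preserve $b$, it would be loxodromic, and $T$ would fix both of its fixed points, which is impossible.

Suppose that $b(p_k)\geq-C$ along a subsequence. Sliding $p_k$ towards infinity does not increase its displacement, so we may assume $b(p_k)=-C$. Then $p_k=n_kp_0$, with $n_k$ in the Heisenberg group, and a subsequence of $n_k^{-1}Tn_k$ converges to an element fixing $p_0$. Orbits of unipotent groups on affine varieties are closed, so this element is conjugate to $T$. This is a contradiction.
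\end{proof}

\section{The Miyaoka-Yau inequality}\label{sec:inequality}

Let $(Y,\Theta+D)$ be a minimal dlt pair, and let $\sigma,P$ be as above. Let $\cF\subset\Omega$ be the first term of the Harder-Narasimhan filtration, possibly zero, at which $\widehat\mu$ is maximal. Let $r$ be its rank, and let $\cQ_i$ ($i\geq1$) be the Harder-Narasimhan factors of $\cQ=\Omega/\cF$, of ranks $r_i$. Subsheaves of $\cF$ of rank $<r$ have strictly smaller $\widehat\mu$. By concavity of the polygon and by (SP), one has $0\leq\mu(\cQ_i)\leq\widehat\mu(\cF)$.

Write $\xi_0=c_1(\cF)$ and $\xi_i=c_1(\cQ_i)$. Lemma~\ref{lem:BG} gives
\begin{equation}\label{eq:sum}
2\ch_2(\Omega)\sigma\leq\frac{\xi_0^2\sigma}{r+1}+\sum_{i\geq1}\frac{\xi_i^2\sigma}{r_i}.
\end{equation}
If $K^2\sigma>0$, we may take $P=K$, and the Hodge index theorem yields
\begin{equation}\label{eq:muhat}
2\ch_2(\Omega)\sigma\leq\frac{\widehat\mu(\cF)\deg\cF+\sum_i\mu(\cQ_i)\deg\cQ_i}{K^2\sigma}\leq\widehat\mu(\cF).
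\end{equation}
We first recall how Miyaoka's inequality follows.

\begin{prop}\label{prop:miyaoka}
One has $(3c_2(\Omega)-K^2)\sigma\geq0$ for every nef product $\sigma$.
\end{prop}

\begin{proof}
We may assume that the factors of $\sigma$ are ample, and we must show that $2\ch_2(\Omega)\sigma\leq K^2\sigma/3$.

Suppose $K^2\sigma>0$. By \eqref{eq:muhat}, we are done unless $r=1$ and $\deg\cF>\frac23K^2\sigma$. In that case, Lemma~\ref{lem:BG}(b) reads $\xi_0^2\sigma\leq\xi_0^2\sigma/2$, so $\xi_0^2\sigma\leq0$. Then \eqref{eq:sum} gives $2\ch_2(\Omega)\sigma\leq(\deg\cQ)^2/K^2\sigma\leq K^2\sigma/9$.

Suppose $K^2\sigma=0$, and take $P=K+\delta A$ with $A$ ample. We have $0\leq\xi_iP\sigma\leq\delta KA\sigma$ and $P^2\sigma\geq2\delta KA\sigma$, so $\xi_i^2\sigma\leq\frac\delta2KA\sigma$. The numbers $\xi^2\sigma$, for $\xi$ the class of a line bundle on $\cY$, have bounded denominators. For small $\delta$, we thus get $\xi_i^2\sigma\leq0$ for all $i\geq0$, and \eqref{eq:sum} concludes.
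\end{proof}

\begin{defi}
If $\nu\geq2$, a nef product $\sigma$ is \emph{admissible} if $K^2\sigma>0$ and, for slopes computed with $K\sigma$,
\[
\mu_{\max}(\Omega)<\frac{\nu}{\nu^2-1}\,K^2\sigma.
\]
If $\nu\leq1$, every nef product is called admissible.
\end{defi}

\begin{prop}\label{prop:inequality}
If $\sigma$ is admissible, then $\MY\cdot\sigma\geq0$. If $\nu\geq2$ and equality holds, then for $P=K$ one has $r=\nu$ and $\xi_0\equiv_\sigma K$, and both $\cF$ and $\cQ$ realize equality in Lemma~\ref{lem:BG}.
\end{prop}

\begin{proof}
For $\nu\leq1$, use Proposition~\ref{prop:miyaoka}. Let $\nu\geq2$. Every $\cG\subset\Omega$ of rank $<\nu$ satisfies
\begin{equation}\label{eq:gap}
\widehat\mu(\cG)\leq\frac{\nu-1}{\nu}\mu_{\max}(\Omega)<\frac{K^2\sigma}{\nu+1}.
\end{equation}
Since $\deg\cF\leq K^2\sigma$, we get $\widehat\mu(\cF)\leq K^2\sigma/(\nu+1)$, with equality only if $r=\nu$ and $\deg\cQ=0$. The inequality now follows from \eqref{eq:muhat}. In the equality case, all the intermediate inequalities are equalities. In particular $\xi_0^2\sigma=\xi_0K\sigma=K^2\sigma$, so $\xi_0\equiv_\sigma K$.
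\end{proof}

\begin{lem}\label{lem:admissible}
If $K$ is big, then $K^{n-2}$ is admissible. If $Y$ is a good model of $X$ and $H$ is ample on $X$, then $(K+\varepsilon H)^{n-2}$ is admissible for all small $\varepsilon>0$.
\end{lem}

\begin{proof}
The first assertion follows from (SS). For the second, assume $\nu\geq2$ and put $v=K^\nu H^{n-\nu}>0$. For $0\neq\cG\subset\Omega$, let $g_i=c_1(\cG)K^iH^{n-1-i}/\rk\cG$, with the convention $g_n=0$. These numbers have bounded denominators, and vanish for $i>\nu$. By (SP), they are bounded above, and $g_\nu\leq0$. For $\sigma=(K+\varepsilon H)^{n-2}$, we have
\begin{align*}
\mu(\cG)&\leq\tbinom{n-2}{\nu-1}g_\nu\,\varepsilon^{n-\nu-1}+\tbinom{n-2}{\nu-2}g_{\nu-1}\,\varepsilon^{n-\nu}+C\varepsilon^{n-\nu+1},\\
K^2\sigma&=\tbinom{n-2}{\nu-2}v\,\varepsilon^{n-\nu}+O(\varepsilon^{n-\nu+1}),
\end{align*}
with $C$ independent of $\cG$. If $g_\nu<0$, then $\mu(\cG)<0$ for $\varepsilon$ smaller than a constant independent of $\cG$.

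Suppose $g_\nu=0$. Add to the boundary a general $\Q$-divisor of class $tH$. This enlarges the orbifold cotangent sheaf, so (SS) gives
\[
\sum_i\tbinom{n-1}{i}g_i\,t^{n-1-i}\leq\tfrac1n(K+tH)^n.
\]
Letting $t\to0$, we get $g_{\nu-1}\leq v/\nu$. Hence $\mu_{\max}(\Omega)\leq(\frac1\nu+O(\varepsilon))K^2\sigma$, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:filtration}
Let $A$ be ample on $Y$. Assume that $\sigma=A^{n-2}$ is admissible and that $\MY\cdot\sigma=0$. After shrinking $Y^\circ$, there is a filtration of $\Omega$ by subbundles, with first term $\cF$ of rank $r$ and further quotients $\cQ_i$ of ranks $r_i$, having the following properties for some ample class $P$.
\begin{enumerate}
\item If $\nu=0$, then $\cF=0$. Otherwise $r\geq\nu$, and $\widehat\mu(\cG)<\widehat\mu(\cF)$ for every $\cG\subset\cF$ of rank $<r$.
\item The $\cQ_i$ are stable. Both $\cF$ and the $\cQ_i$ realize equality in Lemma~\ref{lem:BG}.
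\item $c_1(\cF)\equiv_\sigma\lambda_0K$ and $c_1(\cQ_i)\equiv_\sigma\lambda_iK$ for rational numbers $\lambda_i$. If $\nu\geq1$, then $\lambda_0>0$ and $\sum_{i\geq0}\lambda_i=1$. If $\nu\neq1$, then $\lambda_i=0$ for $i\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $P=K+\delta A$ with $\delta$ small. If $\nu\geq2$, use the sheaves of Proposition~\ref{prop:inequality}. The gap in \eqref{eq:gap} persists for $P$. The sheaf $\cQ$ has degree $0$, so it is semistable by (SP).

If $\nu\leq1$, use the sheaves of the proof of Proposition~\ref{prop:miyaoka}. Equality forces $\xi_i^2\sigma=0$ for all $i$. If $\nu=0$, all degrees vanish, so $\cF=0$ and $\xi_i\equiv_\sigma0$. If $\nu=1$, the $\xi_i$ lie in the closed positive cone of the intersection form, and their sum $K$ is isotropic. They are therefore proportional to $K$. Moreover $\widehat\mu(\cF)\geq\widehat\mu(\Omega)>0$.

Finally, replace each semistable factor by its Jordan-H\"older factors. By Lemma~\ref{lem:BG}(a) and the Hodge index theorem, these again realize equality, and have the same $c_1/\rk$ modulo $\equiv_\sigma$. All factors are locally free in codimension $2$, by Lemma~\ref{lem:BG}.
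\end{proof}

\section{Propagation of equality to an ample polarization}\label{sec:propagation}

Let $(Y,\Theta+D)$ be a dlt pair, and let $E$ be a component of $D$. By adjunction, $K|_E=K_E+\Delta_E$, where $(E,\Delta_E)$ is dlt with standard coefficients. Over the big open subset $E\cap Y^\circ$, its orbifold is the component $\cE$ of $\cD$ lying over $E$. If $\Omega_E$ denotes its logarithmic cotangent bundle, we have there the residue sequence
\begin{equation}\label{eq:residue}
0\longrightarrow\Omega_E\longrightarrow\Omega|_{\cE}\longrightarrow\cO_{\cE}\longrightarrow0.
\end{equation}
This sequence does not compute $c_2(\Omega)\cdot E$, because $Y$ need not be an orbifold in codimension $3$.

\begin{prop}\label{prop:adjunction}
Assume that $n\geq3$ and that $E$ is $\Q$-Cartier. Then $c_2(\Omega)\cdot E\cdot\tau\geq c_2(\Omega_E)\cdot\tau$ for every product $\tau$ of $n-3$ nef classes on $Y$.
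\end{prop}

\begin{proof}
We may assume that $\tau$ is the class of a general complete intersection threefold $T$ of very ample divisors. Then $T\setminus Y^\circ$ is finite, and $S=E\cap T$ is a compact orbifold surface. Off a finite subset of $S$ we have the bundles $\Omega|_{\cE}$ and $\cO(\cE)|_{\cE}$. Let $\overline\Omega$ and $\mathcal L$ be their reflexive extensions to this orbifold; they are locally free. By \eqref{eq:residue}, $\overline\Omega/\Omega_E$ is an ideal of finite colength. Hence
\[
c_1(\overline\Omega)^2=K^2E\tau,\qquad c_2(\overline\Omega)\geq c_2(\Omega_E)\tau.
\]

Let $kE$ be Cartier. For $0\leq i\leq k$, let $\cS_i$ be the reflexive sheaf on $T$ extending the direct image of $(\Sym^m\Omega)(-i\cE)$. Then $\cS_k=\cS_0(-kE)$. Since $\cS_{i+1}$ is reflexive, $\cS_i/\cS_{i+1}$ has no non-zero section with finite support. It therefore embeds, with finite colength, in the direct image of $\Sym^m\overline\Omega\otimes\mathcal L^{-i}$. By \eqref{eq:RR},
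\[
\chi(\cS_0)-\chi(\cS_0(-kE))\leq k\,\frac{m^{n+1}}{(n+1)!}\,(c_1^2-c_2)(\overline\Omega)+O(m^n).
\]
Write $kE|_T\sim G_1-G_2$, with $G_1,G_2$ general very ample divisors. They lie in $Y^\circ$, and the left hand side equals
\[
\chi\big(\cS_0(G_2)|_{G_1}\big)-\chi\big(\cS_0(G_2)|_{G_2}\big)=k\,\frac{m^{n+1}}{(n+1)!}\,(K^2-c_2(\Omega))E\tau+O(m^n).
\]
Letting $m\to\infty$, we get $c_2(\Omega)E\tau\geq c_2(\overline\Omega)$.
\end{proof}

\begin{prop}\label{prop:propagation}
Let $(Y,\Theta+D)$ be a minimal dlt pair such that the components of $D$ are $\Q$-Cartier. Let $\beta$ be a class such that $\beta-K$ is nef, and $\beta-N$ is ample for some effective $N$ supported on $D$. Assume that $\beta^{n-2}$ is admissible and that $\MY\cdot\beta^{n-2}=0$. Then for small $\delta>0$, the class $A=\beta-\delta N$ is ample, $A^{n-2}$ is admissible, and $\MY\cdot A^{n-2}=0$.
\end{prop}

\begin{proof}
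Put $\sigma_k=\beta^kA^{n-2-k}$, and expand it using $A=(1-\delta)\beta+\delta(\beta-N)$. By (SP), the slopes of subsheaves of $\Omega$ are bounded above on each term. So all the $\sigma_k$ are admissible for small $\delta$, and $\MY\cdot\sigma_k\geq0$.

We show by descending induction that $\MY\cdot\sigma_k=0$. Assume this for $\sigma:=\sigma_{k+1}$, and let $\tau=\beta^kA^{n-3-k}$, so that $\sigma=\beta\tau$ and $\sigma_k=\sigma-\delta N\tau$. It suffices to show that $\MY\cdot E\tau\geq0$ for each component $E$ of $D$. By Proposition~\ref{prop:adjunction}, this follows from
\begin{equation}\label{eq:goal}
2(\nu+1)\ch_2(\Omega_E)\tau\leq K^2E\tau.
\end{equation}
If $K^2E\tau=0$, this is Proposition~\ref{prop:miyaoka} on $E$. We may thus assume $K^2E\tau>0$. Then $\nu\geq2$, and $\beta^2E\tau\geq\kappa:=KE\sigma>0$. Let $\cF$ be the sheaf given by Proposition~\ref{prop:inequality} for $\sigma$. Degrees on $E$ are computed with $\sigma|_E$, so $\cF|_{\cE}$ has degree $\kappa$.
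\medskip

\noindent\emph{Step 1. Every quotient of $\cF|_{\cE}$ has slope at least $\kappa/(\nu+1)$.}
We use an elementary modification, as in Bogomolov's restriction theorem. Let $\mathcal R$ be a quotient of rank $s$ and degree $e$, which we may assume locally free. On the $\ell$-th root stack along $\cE$, write $\cE=\ell\cE_\ell$, and let $\cF_\ell$ be the kernel of $\cF\to\mathcal R|_{\cE_\ell}$. Its degree with respect to $K\sigma$ is $K^2\sigma-O(1/\ell)$, and its subsheaves of rank $<\nu$ satisfy \eqref{eq:gap}. So Lemma~\ref{lem:BG}(b) applies for large $\ell$. Since $\cF$ itself realizes equality, we obtain
\[
0\leq\big(c_1^2-2(\nu+1)\ch_2\big)(\cF_\ell)\,\sigma=\frac2\ell\big((\nu+1)e-s\kappa\big)+O(\ell^{-2}).
\]
This proves the claim.
\medskip

\noindent\emph{Step 2. Proof of \eqref{eq:goal}.}
By Step 1, the residue $\cF|_{\cE}\to\cO_{\cE}$ vanishes. Since $\cF$ is saturated, $\cF|_{\cE}$ then embeds in $\Omega_E$. By (SP), its saturation $\cF_E$ still has degree $\kappa$, and $\cQ_E=\Omega_E/\cF_E$ is semistable of degree $0$. By Step 1, $\cF_E$ satisfies the hypothesis of Lemma~\ref{lem:BG}(b) on $E$, for the nef product $\tau$ and $P=\beta$.

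Let $q=c_1(\cQ_E)$. The Hodge index theorem gives $q^2\tau\leq0$, so $\ch_2(\cQ_E)\tau\leq0$. By (SP), $Kq\tau\geq0$. Therefore
\[
2(\nu+1)\ch_2(\Omega_E)\tau\leq(K|_E-q)^2\tau\leq K^2E\tau.\qedhere
\]
\end{proof}

\section{Flat structures and the period map}\label{sec:flat}

In Sections~\ref{sec:flat} to \ref{sec:uniformization}, we make the following assumption.
\begin{enumerate}
\item[$(*)$] $(Y,\Theta+D)$ is a minimal dlt pair, the components of $D$ are $\Q$-Cartier, and $A$ is an ample class such that $A^{n-2}$ is admissible and $\MY\cdot A^{n-2}=0$.
\end{enumerate}
We keep the notation of Proposition~\ref{prop:filtration}, and fix a smooth metric $h_K$ on the $\Q$-line bundle $K$, with curvature $\vartheta$. The passage from surfaces to $Y$ in the next proof is a variant of the methods of \cite{Moc06,GKPT19,Cad24}.

\begin{prop}\label{prop:flat}
The following holds over a big open subset of $\cY$.
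\begin{enumerate}
\item Each $\cQ_i$ has a hermitian metric $h_i$ with curvature $\frac{\lambda_i}{r_i}\vartheta\otimes\mathrm{Id}$.
\item If $\nu\geq1$, there is a multivalued holomorphic map $\psi$ from the complement of $\cD$ to $\B^r$, with Zariski dense monodromy $\rho$ in $\PU(r,1)$, whose differential identifies $\psi^*\Omega^1_{\B^r}$ with $\cF$. The induced metric $h$ on $\cF$ is adapted at the general points of $D$.
\end{enumerate}
\end{prop}

\begin{proof}
Take an adapted cover $Z\to Y$, with group $G$, on which $K$ has a root of sufficiently divisible order. On $Z$, consider the reflexive extensions of the logarithmic Higgs bundles
\[
\cV_0=(\cF\oplus\cO)\otimes K^{-\lambda_0/(r+1)},\qquad\cV_i=\cQ_i\otimes K^{-\lambda_i/r_i},
\]
the field being zero for $i\geq1$. The $\cV_i$ ($i\geq1$) are polystable, since the cover is Galois. Let $Z_1\subset Z$ be a big open set over $Y^\circ$ on which $Z$ and the reduced preimage of $D$ are smooth. Let $Z^0\subset Z_1$ be the complement of this preimage, and let $\cV$ be one of the $\cV_i$, $i\geq0$.
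\medskip

\noindent\emph{Step 1. Harmonic metrics on surfaces.}
Let $S\subset Z$ be a general complete intersection surface of multiples of $A$, of rapidly increasing degrees, and let $\widetilde S$ be a log-resolution. By (R) and the description of Higgs subsheaves in the proof of Lemma~\ref{lem:BG}, $\cV|_{\widetilde S}$ is $P$-polystable. It has degree $0$ and $\ch_2=0$. Its stable summands remain stable for a nearby ample class. By (H1) and the Hodge index theorem, each has $\ch_2\leq0$; so each has $\ch_2=0$ and $c_1\equiv0$. Thus $\cV|_{\widetilde S}$ has an adapted pluriharmonic metric, and its local system on $S\cap Z^0$ is semisimple by (H2). By the Lefschetz theorem \cite{GM88}, $\pi_1(S\cap Z^0)=\pi_1(Z^0)$. We get a representation $\rho_S$ of $\pi_1(Z^0)$.
\medskip

\noindent\emph{Step 2. Extension to $Z^0$.}
We may assume $n\geq3$. We choose successively general hypersurfaces $H_1,\dots,H_{2n-4}$ of rapidly increasing degrees, and put $S_j=H_{j+1}\cap\dots\cap H_{j+n-2}$. The curve $S_j\cap S_{j+1}$ lies in $Z_1$, and the fundamental group of its trace on $Z^0$ surjects onto $\pi_1(Z^0)$. By (H3), all the $\rho_{S_j}$ are isomorphic.

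By (H2), $\rho_{S_0}$ comes from a tame purely imaginary harmonic bundle on $Z^0$. Its prolongation gives a reflexive Higgs sheaf $\cV'$ on $Z$, which is fixed before we choose the hypersurfaces defining $S_{n-2}$. By uniqueness, its restriction to $S_{n-2}$ is the harmonic bundle of Step 1. So its parabolic structure along $Z_1\setminus Z^0$ is trivial, and $\cV'|_{S_{n-2}}\cong\cV|_{S_{n-2}}$ as Higgs sheaves.

For a reflexive sheaf $\mathcal H$ on a normal projective variety of dimension at least $2$, one has $H^i(\mathcal H(-mA))=0$ for $i\leq1$ and $m\gg0$. With $\mathcal H=\mathcal Hom(\cV',\cV)$, this extends the isomorphism to a morphism on $Z$, one hypersurface $H$ at a time. At each stage, the commutator with the Higgs fields restricts on $H$ to a section of $\mathcal H(-H)|_H$. The same vanishing shows that this section is zero, and then that the commutator is zero. The determinant of the resulting morphism has no zero divisor, since it has none on $S_{n-2}$. Hence $\cV'\cong\cV$, and $\cV$ has a pluriharmonic metric on $Z^0$, adapted along $Z_1\setminus Z^0$.
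\medskip

\noindent\emph{Step 3. Proof of (1).}
For $i\geq1$, the metric is flat. Being adapted, it has trivial local monodromy, and extends to $Z_1$. Twisting by $h_K$ gives a metric with the required curvature on the pull-back of $\cQ_i$. The group $G$ preserves our root of $K$ up to torsion line bundles. By (H3), applied to general complete curves, all $G$-conjugates of this metric therefore have the same Chern connection. Their average is an invariant metric with the same curvature. Locally, it is flat after multiplication by a function coming from $Y$. The inertia groups of $Z\to\cY$ act trivially on the fibers of $\cQ_i$, so they fix the parallel frames. Hence the metric descends.
\medskip

\noindent\emph{Step 4. Proof of (2).}
At a general point, the values of the Higgs field of $\cV_0$ and their adjoints generate the Lie algebra $\mathfrak{sl}_{r+1}$. By (H2), the local system and its traceless adjoint are thus irreducible on every finite \'etale cover of $Z^0$. It follows that the Lie algebra of the Zariski closure of the projective monodromy is all of $\mathfrak{sl}_{r+1}$. By (H3), applied to general curves, the adapted metric is unique up to a scalar.

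In particular, the metric is invariant under multiplication of the first summand of $\cV_0$ by a complex number of modulus one, so the two summands are orthogonal. We obtain a polarized variation of Hodge structure with Hodge numbers $(r,1)$. Its period map $\psi$ takes values in $\B^r$, and its differential identifies $\psi^*\Omega^1_{\B^r}$ isometrically with the pull-back of $\cF$.

By uniqueness again, this metric on $\cF$ is $G$-invariant. Since $\psi$ is generically submersive, for $g\in G$ we have locally $\psi\circ g=T_g\circ\psi$, for a unique $T_g\in\PU(r,1)$. If $g$ is in the inertia group of $Z\to\cY$ at $z$, then $T_g$ fixes $\psi(z)$ and acts trivially on its cotangent space, so $T_g=1$. Hence $\psi$ descends.
\end{proof}

We put $\omega=\psi^*\omega_{\B}$. If $\nu=0$, we take $\psi$ to be the constant map to $\B^0$.

\section{Asymptotic structure of the period map}\label{sec:asymptotic}

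\subsection{Local charts}\label{sec:charts}
Since $D$ is $\Q$-Cartier, $(Y,\Theta)$ is klt. Near $y\in Y$, the index one cover of $K_Y+\Theta$ is a klt germ without boundary. The local fundamental group of its smooth locus is finite \cite{Bra21}. We thus get a finite Galois cover $V$ of a neighborhood of $y$, \'etale over $\cY$, such that $V$ is Stein and klt, and $V_{\rm reg}$ is simply connected. We call $V$ a \emph{chart}. If $D_V$ is the reduced preimage of $D$, then $(V,D_V)$ is dlt, since the cover is \'etale over the generic points of the log-canonical centers.

On a big open subset of $V$, the metric $h_i$ becomes flat after multiplication by a local weight of $h_K^{-\lambda_i/r_i}$. So \emph{each $\cQ_i$ extends to a trivial bundle on $V$}, and $h_i$ extends with it. Since $\det\cF=K\otimes\bigotimes_i\det\cQ_i^{-1}$, it also follows that, for $\nu\geq1$,
\begin{equation}\label{eq:detflat}
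\det\cF\otimes K^{-\lambda_0}\ \text{ is a unitary flat $\Q$-line bundle on $Y$.}
\end{equation}

\subsection{The two types of boundary components}
Near a general point of a component $D_j$ of $D$, choose coordinates with $D_j=\{z_1=0\}$, and let $T_j$ be the local monodromy of $\psi$. By the Schwarz-Pick lemma, on angular sectors,
\begin{equation}\label{eq:schwarz}
d(\psi,T_j\psi)\to0,\qquad d(0,\psi)=O(\log|\log|z_1||)\qquad(z_1\to0).
\end{equation}
So $T_j$ is either parabolic or has a fixed point in the ball. Let $D^c$ be the union of the components with parabolic monodromy, and let $M=Y\setminus D^c$. The normal form in the next proof is that of \cite{Cad24}.

\begin{lem}\label{lem:elliptic}
If $D_j\not\subset D^c$, then $\psi$ extends holomorphically across the general points of $D_j$, and $d\psi_1,\dots,d\psi_r$ generate $\cF$ there.
\end{lem}

\begin{proof}
We may assume that $T_j$ is a diagonal unitary matrix. Since $\psi$ is bounded, $\psi_p=z_1^{\alpha_p}\varphi_p$, with $0\leq\alpha_p<1$ and $\varphi_p$ holomorphic. By the maximum principle, $\psi$ stays locally in a compact subset of the ball. Now $\eta_p=z_1^{-\alpha_p}d\psi_p$ is a logarithmic form, hence a section of $\cF$, and the norm of $\eta_1\wedge\dots\wedge\eta_r$ is comparable to $|z_1|^{-\sum\alpha_p}$. Since $h$ is adapted, all the $\alpha_p$ vanish, and this section does not vanish along $D_j$.
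\end{proof}

\begin{prop}\label{prop:smooth}
Over $M$, the charts are smooth. They define an orbifold $\cM$ with a simple normal crossing divisor, on which our filtration extends to a filtration of the logarithmic cotangent bundle by subbundles. The map $\psi$ extends to a multivalued submersion on $\cM$, with $\psi^*\Omega^1_{\B^r}=\cF$.
\end{prop}

\begin{proof}
Let $V$ be a chart over $M$. By Lemma~\ref{lem:elliptic}, $\psi$ is defined on a big open subset of $V_{\rm reg}$, which is simply connected. So it extends holomorphically to $V$, with values in the open ball by the maximum principle. Thus $\cF$ is trivial, with frame $(d\psi_p)$.

Outside a subset $\Sigma$ of codimension at least $3$, the sheaf $\Omega^{[1]}_V(\log D_V)$ is therefore an iterated extension of trivial bundles. As $V$ is Stein and Cohen-Macaulay, $H^1(V\setminus\Sigma,\cO)=0$, so the extensions split. By reflexivity, the sheaf is free on $V$, and the filtration is split on $V$. By Bergner's theorem \cite{Ber20}, a dlt pair with locally free logarithmic cotangent sheaf is smooth, with simple normal crossing reduced boundary.
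\end{proof}

\subsection{Completeness near the parabolic components}

\begin{prop}\label{prop:complete}
One has $K|_{D^c}\equiv0$. For any $x_0\in\cM$ and $L>0$, the points that can be joined to $x_0$ by a path of $\omega$-length at most $L$ form a relatively compact subset of $M$.
\end{prop}

\begin{proof}
Let $D_j$ be a component of $D^c$, and let $O$ be a small conical neighborhood in $Y$ of a point $y\in D_j$. Put $O^0=O_{\rm reg}\setminus\operatorname{Supp}(\Theta+D)$. Fix a branch of $\psi$ on the universal cover of $O^0$. Let $\Gamma_y$ be its monodromy group, and let $T_j\in\Gamma_y$ be the image of a meridian of $D_j$.
\medskip

\noindent\emph{Step 1. The element $T_j$ is central in $\Gamma_y$.}
The group $\Gamma_y$ is finitely generated and linear, hence residually finite. So it suffices to check this in each finite quotient. Let $O'\to O$ be the corresponding normal Galois cover. Its ramification index over a component of $\Theta$ of coefficient $1-\frac1m$ divides $m$. Hence, for small $\eta>0$, the plt boundary $\Theta+D_j+(1-\eta)(D-D_j)$ has an effective crepant pull-back, which is again plt. The reduced preimage of $D_j$ is thus normal \cite[Propositions 5.20 and 5.51]{KM98}. It is connected, because $O'$ has a single point over $y$, so it is irreducible.

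All the conjugates of the meridian therefore have the same image in the Galois group, namely the canonical generator of the inertia group of this divisor. This image is central.
\medskip

\noindent\emph{Step 2. Local Busemann functions.}
Let $b$ be a Busemann function for $T_j$. By Step 1 and Lemma~\ref{lem:parabolic}, $u_j=b\circ\psi$ is single-valued on $O^0$. It is plurisubharmonic, and has sub-logarithmic growth at the general points of the boundary, by \eqref{eq:schwarz}. So it extends as a plurisubharmonic function in codimension one, and then to the normal space $O$. By \eqref{eq:schwarz} and Lemma~\ref{lem:parabolic}, the extension equals $-\infty$ on a dense open subset of $D_j\cap O$, hence on all of $D_j\cap O$. By upper semicontinuity, $u_j$ tends to $-\infty$ at $y$.

The metric $k_j=e^{(r+1)u_j}\det h$ on $\det\cF$ is flat on $O^0$. Its local weights also have sub-logarithmic growth, since $h$ is adapted. Applying the same extension argument to a weight and to its opposite, we see that the weight is locally bounded. It thus extends pluriharmonically to a resolution of $O$, and descends to a continuous function on $O$. So $k_j$ extends, and restricts to a flat metric on $D_j\cap O$.
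\medskip

\noindent\emph{Step 3. Gluing along one component.}
Fix an element $T$ in the conjugacy class of $T_j$ in $\PU(r,1)$, and a Busemann function $b$ for $T$. To $gTg^{-1}$ we attach the function $b\circ g^{-1}$; this is well defined by Lemma~\ref{lem:parabolic}. With this normalization, the germ of $u_j$ at $y$ depends neither on the branch of $\psi$ nor, by Step 1, on the meridian. The germs thus glue to a function $u_j$ near $D_j$, and $k_j$ is a flat metric on $\det\cF|_{D_j}$. Since $\lambda_0>0$, \eqref{eq:detflat} shows that $K|_{D^c}\equiv0$.
\medskip

\noindent\emph{Step 4. Gluing the components.}
By adjunction, $K|_{D^c}$ is the log-canonical divisor of a semi-log-canonical pair on $D^c$. Gongyo \cite{Gon13} proved that such a divisor is torsion as soon as it is numerically trivial. By \eqref{eq:detflat}, $\det\cF|_{D^c}$ therefore has a continuous metric $k_0$ which is flat on every component. By the maximum principle, $k_j/k_0$ is constant on $D_j$. We add a constant to $u_j$ so that $k_j=k_0$ on $D_j$.

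If $y\in D_i\cap D_j$, the parabolic elements $T_i,T_j\in\Gamma_y$ commute, so they have the same fixed point. Thus $u_i-u_j$ is constant near $y$, and this constant is zero because $k_i=k_j$ at $y$. The $u_j$ now glue to a function $u$ on $\mathcal N\setminus D^c$, for a compact neighborhood $\mathcal N$ of $D^c$. It tends to $-\infty$ along $D^c$, it is bounded on $\partial\mathcal N$, and $|du(v)|\leq C|v|_\omega$ for every tangent vector $v$. Hence $u$ is uniformly bounded below on the portions inside $\mathcal N$ of the paths considered in the statement.
\end{proof}

\section{Uniformization}\label{sec:uniformization}

\subsection{The fibration}

\begin{prop}\label{prop:fibration}
Under $(*)$, one has $r=\nu$, and $\Gamma=\rho(\pi_1(\cM))$ is a lattice. The map $\psi:\widetilde{\cM}\to\B^\nu$ is a differentiably trivial fibration with connected fibers. It induces a proper map $M\to\Gamma\backslash\B^\nu$, which extends to a morphism $f:Y\to(\Gamma\backslash\B^\nu)^*$.
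\end{prop}

\begin{proof}
We may assume $\nu\geq1$.
\medskip

\noindent\emph{Step 1. The map $\psi$ is a fibration.}
Choose a Riemannian metric on $\cM$, and call horizontal the vectors orthogonal to $\ker d\psi$. By Proposition~\ref{prop:complete}, a horizontal lift of a geodesic segment stays over a compact subset of $M$. There, its speed is comparable to its speed for $\omega$. So such lifts exist for all time. Lifting the radial geodesics gives $\widetilde{\cM}\simeq\psi^{-1}(0)\times\B^r$. In particular, the fibers of $\psi$ are connected. We call their images in $M$ the \emph{leaves}.
\medskip

\noindent\emph{Step 2. One has $r=\nu$, and some leaf is not dense.}
By Selberg's lemma, on a finite \'etale cover of $\cM$ the image of $\rho$ is torsion-free, so $\rho$ factors through the fundamental group of the coarse space. We apply \cite[Corollary B]{CDY22}, which concerns Zariski dense representations of the fundamental group of a normal quasi-projective variety in a semisimple group. It states that, after a further finite \'etale cover and a proper birational modification, $\rho$ is pulled back by a dominant morphism $g$, with connected general fibers, to a variety $R$ of log general type. We may take $R$ smooth, with log smooth compactification $(\overline R,D_R)$. On a general fiber of $g$, the map $\psi$ is single-valued and bounded, hence constant. So $d:=\dim R\geq r$.

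Let $Y'$ be the normalization of $Y$ in this cover, with its crepant boundary. Let $W\to Y'$ be a log-resolution on which $g$ is a morphism to $\overline R$, and give coefficient $1$ to the exceptional divisors. Then $K_W+\Delta_W=K+G$, with $G\geq0$ exceptional. Since $g^{-1}(D_R)$ lies over $D^c$, the sheaf $g^*\Omega^1_{\overline R}(\log D_R)$ embeds in the orbifold cotangent bundle of $(W,\Delta_W)$. By (SP), $K+G-g^*L$ is pseudo-effective for some ample $\Q$-divisor $L$ on $\overline R$. Therefore, on $W$ and for $t>0$,
\[
(K+tA)^n=\vol(K+tA+G)\geq(g^*L+tA)^n\geq c\,t^{n-d},
\]
with $c>0$. The left hand side is $O(t^{n-\nu})$, so $d\leq\nu$. As $\nu\leq r\leq d$, the three numbers are equal.

The Zariski closure in $M$ of the image of a general fiber of $g$ has dimension $n-\nu$, and is tangent to $\ker d\psi$. It is thus a union of leaves, and it is not dense.
\medskip

\noindent\emph{Step 3. Conclusion.}
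If $\Gamma$ were dense in $\PU(\nu,1)$, every leaf would be dense, by Step 1. A Zariski dense subgroup of this simple Lie group is dense or discrete, so $\Gamma$ is discrete.

A point of $M$ lying over a given compact subset of $\Gamma\backslash\B^\nu$ can be joined to $x_0$ by a horizontal path of bounded length, followed by a path in a leaf. The latter has $\omega$-length zero. So $M\to\Gamma\backslash\B^\nu$ is proper, by Proposition~\ref{prop:complete}.

By the Schwarz lemma, $\omega$ has at most Poincar\'e growth on a log-resolution of $Y$. So $\int_M\omega^\nu\wedge\omega_A^{n-\nu}$ is finite, for a K\"ahler form $\omega_A$ in the class $A$. By integration along the fibers, $\Gamma$ has finite covolume.

Finally, since $Y$ is normal, each $y\in D^c$ has arbitrarily small neighborhoods $O$ with $O\setminus D^c$ connected. By properness, their images converge to a single cusp. The map thus extends continuously to $Y$, hence holomorphically, and it is algebraic by GAGA.
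\end{proof}

The conclusions of Steps 1 and 3 hold equally for any connected finite \'etale cover of $\cM$, with its own monodromy group.

\subsection{The structure of the fibration}

\begin{prop}\label{prop:structure}
Under $(*)$, $Y\setminus D$ has an orbifold cover by a model variety with $\nu$-dimensional base, and $K$ is semi-ample. If $\nu=n$, then $(Y\setminus D,\Theta)$ is the orbifold $\Gamma\backslash\B^n$, and $f$ is the morphism to the log-canonical model.
\end{prop}

\begin{proof}
We replace $\cM$ several times by finite \'etale covers. We may first assume that $\Gamma$ is neat. Then $f:\cM\to B=\Gamma\backslash\B^\nu$ is a proper map to a manifold, with connected fibers, and $\cF=f^*\Omega^1_B$.
\medskip

\noindent\emph{Step 1. We remove the stabilizers.}
There are line bundles $\Lambda_i$ on $B$ such that the bundles $\cQ_i\otimes f^*\Lambda_i^{-1}$ are unitary flat. Indeed, if $\nu\neq1$, take $\Lambda_i$ trivial. If $\nu=1$, then $K_B$ has roots of any prescribed order on a finite \'etale cover of the curve $B$, and by \eqref{eq:detflat} we can take $\Lambda_i=K_B^{\lambda_i/(r_i\lambda_0)}$. By Selberg's lemma, we may assume that the direct sum of these flat bundles has torsion-free monodromy group.

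The stabilizers now act trivially on the fibers of $\cF$ and of the $\cQ_i$. Being finite, they act trivially on the fibers of $\Omega$. Hence they are trivial off the boundary, and the complement of the boundary is an orbifold cover $U'$ of $Y\setminus D$. Near a point where the boundary is $\{z_1\cdots z_k=0\}$, we can choose the coordinates so that the stabilizer acts diagonally on $z_1,\dots,z_k$ and fixes the others. So the coarse space is a toroidal embedding of $U'$, to which $\Omega$ descends with its filtration.

A projective toroidal resolution \cite{KKMS73} changes neither $U'$ nor, up to pull-back, the logarithmic cotangent bundle. We obtain a manifold $M'$, projective over $B$, with a simple normal crossing divisor $D'=M'\setminus U'$. Since $f^*\Omega^1_B$ is a subbundle of $\Omega^1_{M'}(\log D')$, all strata of $(M',D')$ are smooth over $B$.
\medskip

\noindent\emph{Step 2. The fibers.}
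Let $(F,D_F)$ be any fiber. The bundle $\Omega^1_F(\log D_F)$ is an iterated extension of the unitary flat bundles $\cQ_i|_F$, so it is numerically flat. By \cite[Corollary 1.7]{DLB22}, there is then a locally trivial fibration $a:F\to T$ onto a finite \'etale quotient of an abelian variety, whose fibers are smooth toric varieties with toric boundary cut out by $D_F$.

The bundles $a^*\Omega^1_T$ and $\Omega^1_{F/T}(\log D_F)$ are flat with finite monodromy; for the second, the monodromy acts by automorphisms of the fan. By uniqueness of Jordan-H\"older factors, their sum is isomorphic to $\bigoplus_i\cQ_i|_F$. A unitary flat connection on a holomorphic bundle over $F$ is unique. So the monodromy group of this sum is both finite and torsion-free, hence trivial. As $\pi_1(F)=\pi_1(T)$, it follows that $T$ is an abelian variety, that $a$ is the Albanese map, and that the character lattices of the fibers of $a$ form a trivial local system on $T$.
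\medskip

\noindent\emph{Step 3. The family.}
Let $M'\to\cA\to B$ be the relative Albanese map. Here $\cA$ is a torsor under an abelian scheme, and is projective over $B$. Such a torsor has finite order, so it acquires a section on a finite \'etale cover of $B$. We may therefore assume that $\cA$ is an abelian scheme.

By Step 2, all strata of $(M',D')$ are smooth over $\cA$, and the fibers are toric pairs. Such pairs are rigid, because their logarithmic tangent bundle is trivial and $H^1(\cO)=0$. So the family is \'etale locally trivial, with structure group an extension of a finite group by $(\C^*)^s$. By Step 2, the finite part of the monodromy is trivial on the fibers of $\cA\to B$. It thus becomes trivial on a finite \'etale cover of $B$. Then $U'\to\cA$ is a principal $(\C^*)^s$-bundle, and
\begin{equation}\label{eq:canonical}
\det\cQ\cong f^*\Lambda,\qquad K_{M'}+D'\sim f^*(K_B+\Lambda),
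\end{equation}
where $\Lambda$ is the determinant of the Hodge bundle of $\cA$.

If $\nu\geq2$, then $\det\cQ$ is flat, so $\Lambda$ has degree zero on every complete curve in $B$. Since $B^*\setminus B$ is finite, two general points of $B$ lie on such a curve. The Hodge line bundle is ample on the moduli space of polarized abelian varieties, so the moduli map is constant. After adding a level structure, $\cA$ is a product. Thus $U'$ is a model variety.
\medskip

\noindent\emph{Step 4. Semi-ampleness.}
Let $Y'$ be the normalization of $Y$ in $U'$, with its morphism $f:Y'\to B^*$. By \eqref{eq:canonical}, $K\sim_{\Q}f^*L+G$, where $L$ is $\Q$-Cartier and $G$ is supported over the cusps. For $\nu=0$, we are done. For $\nu\geq2$, we may take $L=K_{B^*}$, which is ample.

The support of $G$ lies over $D^c$, so both $K$ and $f^*L$ are numerically trivial on it. Hence $G^2A^{n-2}=0$. Restrict to a general complete intersection surface. If $\nu\geq2$, the curves lying over the cusps have a negative definite intersection matrix, so $G=0$. If $\nu=1$, Zariski's lemma shows that $G$ is a pull-back from $B^*$. Then so is $K$, and the corresponding divisor on $B^*$ has positive degree. In both cases, $K$ is the pull-back of an ample class on $B^*$, so it is semi-ample on $Y$ as well.

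If $\nu=n$, then $\Omega=\psi^*\Omega^1_{\B^n}$ is generated by holomorphic forms on the original $\cM$, so $D=D^c$. Moreover $\psi:\widetilde{\cM}\to\B^n$ is \'etale, and is a fibration with connected fibers, hence an isomorphism. This gives the last assertion.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The converse implication}

\begin{prop}\label{prop:converse}
Let $(X,\Delta)$ be a minimal pair. Assume that $U$ has an orbifold cover $U'$ which is a model variety with base of dimension $d$. Then $\nu=d$, and $\MY\cdot H_1\cdots H_{n-2}=0$ for all Cartier divisors $H_i$.
\end{prop}

\begin{proof}
\emph{Step 1. A standard compactification.}
After a finite \'etale base change, $B$ has a smooth toroidal compactification $\overline B$. Its logarithmic cotangent bundle is nef \cite{Cad21}, has big determinant, and satisfies $2(d+1)c_2=d\,c_1^2$ in rational cohomology, by proportionality \cite{Mum77,Mok12}. If $d\neq1$, we compactify $\cA$ as a product. If $d=1$, we may assume that $\cA$ has semistable reduction. It then has a log smooth compactification over $\overline B$ whose relative logarithmic cotangent bundle is the pull-back of the extended Hodge bundle \cite{FC90,Kun98}, and the latter is nef.

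In all cases, extend the $s$ line bundles defining $U'$ to this compactification, and take the fiber product of the associated $\mathbb P^1$-bundles. We get a log smooth compactification $(\overline U,E)$ of $U'$. The bundle $\Omega'=\Omega^1_{\overline U}(\log E)$ is an iterated extension of the bundles above and of trivial ones. So it is nef, its determinant $K'$ has numerical dimension $d$, and
\begin{equation}\label{eq:proportional}
2(d+1)c_2(\Omega')=d\,c_1(\Omega')^2.
\end{equation}
For $d\leq1$, both sides vanish, since the Chern classes come from $\overline B$.
\medskip

\noindent\emph{Step 2. Comparison of the determinants.}
Let $Y$ be a good model of $X$, and let $Y'$ be its normalization in $U'$. The crepant boundary on $Y'$ is the reduced divisor $Y'\setminus U'$. Take a log smooth compactification $(W',E')$ of $U'$ dominating $Y'$ and $\overline U$. Then
\[
K_{W'}+E'=K+G_1=K'+G_2,
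\]
where $G_1,G_2\geq0$ are exceptional over $Y'$ and $\overline U$ respectively. Since $K$ and $K'$ are nef, the negativity lemma, applied in both directions, gives $G_1=G_2$. So $K=K'$ on $W'$, and $\nu=d$. Moreover, $\Omega'\to\Omega^1_{W'}(\log E')$ is an isomorphism off $G_2$, which is exceptional over $Y'$. Thus the pull-backs of $\Omega$ and $\Omega'$ agree over a big open subset of $Y$.
\medskip

\noindent\emph{Step 3. Comparison of the bundles.}
Let $W$ be a projective manifold, generically finite over $Y$, dominating $W'$ and an adapted cover. Over $Y^\circ$, the pull-backs of $\Omega$ and $\Omega'$ are sheaves of rational $1$-forms on $W$. After blowing up, we may assume that their sum $\cS$ is locally free. It is a quotient of $\Omega\oplus\Omega'$, so it is nef over $Y^\circ$.

By Step 2, $\det\cS=K+G$, with $G\geq0$ exceptional. The negativity lemma gives $G=0$, so $\cS=\Omega$. The determinant of the inclusion $\Omega'\subset\cS$ vanishes on an exceptional divisor which is numerically trivial over $Y^\circ$, hence zero. So $\Omega'=\Omega$ over $Y^\circ$. We conclude by evaluating \eqref{eq:proportional} on the preimages of general complete intersection surfaces.
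\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a good model $Y$. The inequality follows from Lemma~\ref{lem:admissible} and Proposition~\ref{prop:inequality}. Its left hand side is a polynomial in $\varepsilon$. We choose $\varepsilon_0$ so that this polynomial has no zero in $(0,\varepsilon_0)$ unless it vanishes identically.

Assume (i), and let $\beta=K+\varepsilon H$ with $\varepsilon$ small and rational. By Lemma~\ref{lem:good}(2), Proposition~\ref{prop:propagation} applies to $\beta$, so $(*)$ holds on $Y$. Since $Y\setminus D\cong U$, Proposition~\ref{prop:structure} gives (iii) and the additional assertions. Proposition~\ref{prop:converse} shows that (iii) implies (ii), which clearly implies (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:miyaoka}]
By Proposition~\ref{prop:miyaoka}, $3c_2-K^2$ is non-negative on all nef products. Suppose that it vanishes on $H^{n-2}$. Since $cH-H_i$ is nef for $c\gg0$, it then vanishes on every nef product $H_1\cdots H_{n-2}$. On such products, $\MY=\frac{2-\nu}{3}K^2$. Thus \eqref{eq:MY} forces $\nu\leq2$, and then $\MY$ vanishes on them, so Theorem~\ref{thm:main} applies. The converse follows from Proposition~\ref{prop:converse}.
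\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Let $(Y,\Theta+D)$ be a small $\Q$-factorialization of a good model, and let $mK$ be Cartier. Fix a rational $t\in(0,1)$ such that $K-tD$ is big and $2nmt<1-t$. By \cite{BCHM10}, the minimal model program with scaling for the klt pair $(Y,\Theta+(1-t)D)$ terminates.

Each step is $K$-trivial. Indeed, $K-tD=t(K_Y+\Theta)+(1-t)K$, so the extremal ray is $(K_Y+\Theta)$-negative. It is spanned by a curve $C$ with $-(K_Y+\Theta)\cdot C\leq2n$. Then $0\leq K\cdot C<1/m$, so $K\cdot C=0$. Thus $mK$ descends, and stays Cartier and nef, and the argument can be repeated.

On the last model, $K$ and $K-tD$ are nef. By the base point free theorem, the classes $K-sD$ with $0<s<t$ are semi-ample. They define the same birational morphism, onto a variety $X_1$ to which $K$ and $D$ descend. Let $(Y_1,\Theta_1+D_1)$ be a good model of the resulting crepant pair. Since $K-sD$ is ample on $X_1$, Lemma~\ref{lem:good} shows that $K-N$ is ample on $Y_1$ for some effective $N$ supported on $D_1$.

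By Lemma~\ref{lem:contraction}, the number $\MY\cdot K^{n-2}$ does not increase under these contractions. It is unchanged by flips, by small modifications and by passing to good models. On $Y_1$, it is non-negative by Lemma~\ref{lem:admissible} and Proposition~\ref{prop:inequality}, so it vanishes. Propositions~\ref{prop:propagation} (with $\beta=K$) and \ref{prop:structure} now apply to $Y_1$. As $X$ and $Y_1$ are crepant birational, $K$ is semi-ample on $X$, and both pairs have the same log-canonical model $(\Gamma\backslash\B^n)^*$.

Finally, suppose that $K$ is positive on the curves meeting $U$. The crepant morphism $X\to(\Gamma\backslash\B^n)^*$ then contracts no curve meeting $U$. It therefore identifies $U$ with the klt locus of the target, which is $\Gamma\backslash\B^n$.
\end{proof}

\end{document}
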